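# Crystallization of Gross–Pitaevskii ground states at high density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lewin and Nam asked whether infinite ground states of the nonlocal Gross–Pitaevskii equation are periodic at high density, "even just in 1D". We prove crystallization in dimensions 1, 2 and 3 for smooth, sufficiently decaying radial potentials whose classical limit crystallizes nondegenerately on the densest lattice. On the line, every infinite ground state is then a translate of one periodic function, up to a constant phase. The hypothesis is verified for the van der Waals potential $1/(1+x^6)$ on the line, for smoothed step potentials in dimensions 1 and 2, and for purely repulsive potentials in dimension 3.

## 1. Introduction

For a radial potential $w$ and $\mu>0$, consider
$$\mathcal F(u)=\int|\nabla u|^2+\frac12\iint w(x-x')|u(x)|^2|u(x')|^2-\mu\int|u|^2 .$$
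Following [LN], $u\in H^1_{\rm unif}(\mathbb R^d;\mathbb C)$ is an *infinite ground state* if no modification of $u$ on a bounded set lowers $\mathcal F$. Nonconstant periodic ground states go back to Gross (1957) and are the standard model of a supersolid [PR]. The two usual potentials are the step $\mathbf 1_{|x|\le1}$ and $1/(1+|x|^6)$.

### Previous results

Lewin and Nam [LN] proved that infinite ground states exist for superstable $w$. If $\hat w$ changes sign and $\mu$ is large, they showed that ground states are far from constant everywhere. They write: "It is an interesting open problem to show that infinite ground states are periodic for large $\mu$, even just in 1D." This is an instance of the crystallization conjecture [BL], and I know of no solution in any dimension.

Aftalion, Blanc and Jerrard [ABJ] related the strongly coupled step potential in a fixed box to sphere packing. Sütő [S2] studied the classical limit $\mu=\infty$. Giuliani, Lebowitz and Lieb [GLL] proved periodicity for a different one-dimensional functional by reflection positivity. The theorems of Theil [T] and Flatley–Theil [FlT], and the recent preprints [MS, O], concern classical point particles.

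### Results

For $d=1,2,3$, let $\Lambda$ be $\mathbb Z$, the triangular lattice or the face-centered cubic lattice, with minimal distance 1. Let $n$ be its density, $S$ its set of unit vectors and $P\subset O(d)$ its point group. We write $\hat f(k)=\int fe^{-ik\cdot x}$ and $\delta_Y=\sum_{y\in Y}\delta_y$. The reciprocal lattice $\Lambda^*$ has minimal distance $k_\Lambda=2\pi$, $4\pi/\sqrt3$, $\pi\sqrt6$ respectively.

Fix $s>5d$. Let $X$ be the space of radial $C^4$ functions with $\langle x\rangle^s\nabla^jw\to0$ at infinity for $j\le4$, with the corresponding supremum norm. Dilations act continuously on $X$.

For measures on a flat torus $\mathbb T=\mathbb R^d/\Gamma$, viewed as periodic measures on $\mathbb R^d$, put $I_w(\nu,\nu')=\int_{\mathbb T}w*\nu\,d\nu'$. With $\gamma_w=\sum_{\lambda\in\Lambda}w(\lambda)$, the *classical excess energy* is
$$\mathcal H_w(\nu)=\tfrac12I_w(\nu,\nu)-\gamma_w\nu(\mathbb T)+\tfrac12\gamma_wn|\mathbb T| .$$
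It is linear in $w$ and vanishes at $\delta_\Lambda$.

Let $h(x)=\sin^2(\pi|x|^2)e^{-|x|^2}$, which vanishes on $\Lambda$, and let $k_0=0.999k_\Lambda$. Fix a radial Schwartz function $\psi>0$ with $\int\psi=1$, such that $\hat\psi$ is positive on $B_{k_0}$ and zero elsewhere. (Convolve the square of a suitable band-limited function with a Gaussian.) Put $w_1=2(\psi*\psi+h)$. By Poisson summation,
$$\mathcal R(\nu):=\mathcal H_{w_1}(\nu)=\int_{\mathbb T}(\psi*\nu-n)^2+I_h(\nu,\nu).$$
By Lemma 3 below, $\mathcal R$ vanishes only at rigid images of $\delta_\Lambda$.

Call $w\in X$ **coercive** if, for some $c>0$, $\mathcal H_w(\nu)\ge c\mathcal R(\nu)$ for all tori and all $\nu\ge0$.

**Theorem 1.** *Let $w_0$ be coercive. For all $w$ in a neighborhood of $w_0$ in $X$ and all $\mu\ge\mu_0(w_0)$, there are $a>0$ and a positive, nonconstant, $a\Lambda$-periodic, $P$-invariant function $u_*$ with the following properties. Let $-p$ be its energy per unit volume and $\mathcal M$ the set of its images under rigid motions. Put*
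$$D_R(u,z)=\min\Big\{1,\inf_{v\in\mathcal M}\big\||u|-v\big\|_{L^2(B_R(z))}\Big\},\qquad J(u)=|\nabla u|^2-|\nabla|u||^2\ge0 .$$

*(a) For each $R$ there is $c_R=c_R(w,\mu)>0$ such that, on every flat torus and for every $u\in H^1(\mathbb T;\mathbb C)$,*
$$\mathcal F(u)+p|\mathbb T|\ \ge\ \int_{\mathbb T}J(u)+c_R\int_{\mathbb T}D_R(u,z)^2dz .$$

*(b) $u_*$ is an infinite ground state. Up to rigid motions and constant phases it is the only periodic one, whatever the period lattice.*

*(c) Every infinite ground state satisfies $\int_Q\big(J(u)+D_R(u,\cdot)^2\big)\le C_{u,R}L^{d-1}$ on all cubes $Q$ of side $L\ge1$.*

*(d) If $d=1$, every infinite ground state equals $e^{i\varphi}u_*(\cdot-t)$ for some constants $\varphi,t$.*

*As $(w,\mu)\to(w_0,\infty)$, we have $a\to1$ and $\gamma_{w_0}u_*^2/\mu\rightharpoonup\delta_\Lambda$.*

**Theorem 2.** *The following potentials are coercive, after a dilation in (i) and (ii).*

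*(i) For $d=1$: $w(x)=1/(1+x^6)$, with any $s\in(5,6)$.*

*(ii) For $d=1,2$: $w(x)=\Theta((|x|-1)/\varepsilon)$ for all small $\varepsilon>0$. Here $\Theta$ is smooth and nonincreasing, equals 1 on $(-\infty,-1]$, vanishes exactly on $[0,\infty)$, and satisfies $\Theta'''\le0$ near 0.*

*(iii) For $d=3$: the positive, strictly decreasing Schwartz potentials of §6.3.*

*(iv) For $d=1,2,3$: $w+\varepsilon w_1$ for every $\varepsilon>0$, whenever $w\in X$ and $\mathcal H_w\ge0$ on nonnegative measures.*

Part (iv) is immediate from linearity. It shows that, among the potentials in $X$ for which $\delta_\Lambda$ is a classical ground state, Theorem 1 applies to a relatively open and dense set.

The discontinuous step is not covered, nor is $1/(1+|x|^6)$ in $d\ge2$. For $d\ge2$ I do not claim that all infinite ground states are periodic: vortices and dislocations are not excluded, but (c) forces them to have zero density.

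### Method

The starting point is the idea by which Lim and Seo [LS] show that an atomic simplex minimizer stays unique and symmetric under small diffusion. One splits a competitor into clusters, imposing neither symmetry nor equal masses. One then aligns the clusters using first moments and a polar decomposition. The remaining interaction error is absorbed by the coercivity that diffusion provides in each well. Here the kinetic energy plays the role of diffusion.

An infinite crystal has no spectral gap, may rotate slowly and may contain defects. We therefore align each cluster separately. This creates first-order errors, which Lemma 6 cancels by resumming them over nearest-neighbor bonds, in the spirit of [T].

## 2. The periodic solution

Testing coercivity with $\nu=0$ gives $\gamma_{w_0}>0$. Multiplying $w$ and $u$ by constants, we may assume $\gamma_{w_0}=1$ and replace $\mathcal F$ by
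$$F(u)=\kappa\int_{\mathbb T}|\nabla u|^2+E_w(|u|^2),\qquad E_w(\nu)=\tfrac12I_w(\nu,\nu)-\nu(\mathbb T),\qquad\kappa=1/\mu .$$
Then $\mathcal H_{w_0}=E_{w_0}+p_0|\mathbb T|$ with $p_0=n/2$.

It suffices to prove Theorem 1 eventually along an arbitrary sequence $(w,\kappa)\to(w_0,0)$. The symbols $o(1)$ and $O(\kappa^\infty)$ refer to this limit. They and all constants in §§2–4 are uniform in the torus and in the competitor.

We use the Lagrange–Gauss theorem: a lattice of minimal distance at least $\ell$ has covolume at least $\ell^d/n$, with equality only for $\ell Q\Lambda$, $Q\in O(d)$.

**Lemma 3.** *Let $\nu\ge0$ be a measure of polynomial growth with $\psi*\nu\equiv n$ and $h(x-x')=0$ for all $x,x'\in\operatorname{supp}\nu$. Then $\nu$ is a rigid image of $\delta_\Lambda$.*

*Proof.* Assume $0\in\operatorname{supp}\nu$. Then $|x|^2$ and $2x\cdot x'$ are integers on the support. So the group $L$ it generates has integer squared norms, and has minimal distance at least 1. It has full rank, since otherwise $\psi*\nu$ would tend to 0 in a normal direction.

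The distribution $\hat\nu$ is $L^*$-periodic and equals $(2\pi)^dn\delta_0$ on $B_{k_0}$. Hence $L^*$ has minimal distance at least $k_0$. The number $N=2^d\operatorname{covol}(L)^2$ is the determinant of twice a Gram matrix, so it is an integer. For $\Lambda$ it equals $d+1$. Lagrange–Gauss for $L^*$ gives
$$N\le(4\pi/k_0)^{2d}/(d+1)<d+2 .$$
Thus $N\le d+1$, and Lagrange–Gauss for $L$ gives $L=Q\Lambda$. The $L^*$-translates of $B_{k_0}$ cover $\mathbb R^d$, so $\hat\nu=\hat\delta_L$. ∎

**Construction of $u_*$.** Let $-p$ be the minimum of $F(u)/|\mathbb T|$ over $a\in[0.9,1.1]$ and real, $a\Lambda$-periodic, $P$-invariant $u$. On these tori, a measure of mean density $\bar\nu$ satisfies $\mathcal R(\nu)\ge|\mathbb T|(\bar\nu-n)^2$ and $|I_{w-w_0}(\nu,\nu)|\le o(1)\bar\nu^2$. So a minimizer $u_*\ge0$ exists and has bounded mass. Comparison with mollifications of $\delta_\Lambda$ and coercivity give
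$$p\to p_0,\qquad \kappa\int_{\mathbb T}|\nabla u_*|^2\to0,\qquad \mathcal R(u_*^2)\to0 .$$

By Lemma 3, every limit point of $(a,u_*^2)$ has the form $(a_0,\delta_{Q\Lambda+b})$ with $a_0\Lambda\subset Q\Lambda$. The index $a_0^d$ is an integer, so $a_0=1$ and $Q\Lambda=\Lambda$. Moreover $b$ is one of the finitely many points of $\mathbb R^d/\Lambda$ fixed by $P$, so translation by $ab$ preserves $P$-invariance. After such translations, $u_*^2\rightharpoonup\delta_\Lambda$.

Finally we dilate space so that $a=1$. This preserves $(w,\kappa)\to(w_0,0)$. We retain that
$$F(u)+p|\mathbb T|\ge0\quad\text{for real, $P$-invariant, $a\Lambda$-periodic $u$ with $a$ near 1,}\tag{1}$$
with equality at $u_*$. The gradient of $F$ at $u_*$ is $P$-invariant, hence zero:
$$-\kappa\Delta u_*+Vu_*=0,\qquad V=w*u_*^2-1 .$$
By the strong maximum principle, $u_*>0$.

**Lemma 4.** *Let $B=B_{1/10}$.*

*(i) For each $t>0$, on $\{\operatorname{dist}(\cdot,\Lambda)\ge t\}$ we eventually have $V\ge c_t>0$, and $u_*=O(\kappa^\infty)$ in $C^4$.*

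*(ii) If $m>0$ and $v=\sqrt m\,u_*+\xi\ge0$ satisfies $\int_Bv^2=m\int_Bu_*^2$, then*
$$q(\xi):=\int_B\kappa|\nabla\xi|^2+V\xi^2\ \ge\ c\int_B(\sqrt\kappa+|x|^2)\xi^2 .$$

*Proof.* (i) We have $V\to V_0:=w_0*\delta_\Lambda-1$ in $C^4$, and $V_0(0)=0$. Testing coercivity with $\delta_\Lambda+t\delta_{\Lambda+x}$ and letting $t\downarrow0$ gives $V_0\ge c\,h*\delta_\Lambda$.

If $h*\delta_\Lambda(x)=0$, then $\Lambda$ and $x$ generate a lattice of minimal distance 1, so $x\in\Lambda$. The terms $\lambda\in S$ make the Hessian of $h*\delta_\Lambda$ at 0 positive definite. Hence $V_0\ge c\operatorname{dist}(\cdot,\Lambda)^2$, which gives the bound on $V$.

For a cutoff $\zeta$, the equation gives $\int V\zeta^2u_*^2\le\kappa\int|\nabla\zeta|^2u_*^2$. Iterating with nested cutoffs shows $u_*=O(\kappa^\infty)$ in $L^2$ away from $\Lambda$. Interior elliptic estimates give the $C^4$ bound.

(ii) Since $V$ is even, $V(x)-V(0)\ge c|x|^2$ on $B$. Let $e_1\le e_2$ be the lowest eigenvalues of $q$ on $H^1(B)$. The rescaled potentials $\kappa^{-1/2}(V(\kappa^{1/4}z)-V(0))$ are at least $c|z|^2$, and converge locally uniformly to $\frac12z\cdot\nabla^2V_0(0)z$. By min–max and Rellich's theorem, the numbers $\kappa^{-1/2}(e_j-V(0))$ converge to the first two eigenvalues of this harmonic oscillator, which are distinct.

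Since $u_*$ is a positive solution, $q\ge0$ on $H^1_0(B)$. Since $V\ge0$ outside $B_{1/20}$, IMS localization gives $e_1\ge-C\kappa$. By (i), a cutoff of $u_*$ is a quasimode for the eigenvalue 0 with error $O(\kappa^\infty)$. Therefore
$$e_1=O(\kappa),\qquad e_2\ge c\sqrt\kappa,\qquad V(0)=O(\sqrt\kappa),$$
and the normalized first eigenfunction is $\varphi_1=u_*+o(1)$ in $L^2(B)$.

The vectors $v$ and $\sqrt m\,u_*$ have equal norms and make an angle at most $\pi/2$. So $|\langle\xi,u_*\rangle|\le\|\xi\|\|u_*\|/\sqrt2$, and thus $\langle\xi,\varphi_1\rangle^2\le\frac23\|\xi\|^2$. This gives $q(\xi)\ge c\sqrt\kappa\|\xi\|^2$. Combine it with $q(\xi)\ge\int_B(c|x|^2-C\sqrt\kappa)\xi^2$. ∎

## 3. Nearly perfect point sets

Let $Y$ be a periodic set with mutual distances at least $0.9$. Sums $\sum_y$ run over one period. A *bond* is a pair of points at distance less than $1.1$, and its *strain* is $\sigma=|y-y'|-1$. Fix a small $t_0=t_0(d)>0$, and let $\Lambda_L=\Lambda\cap\bar B_L$.

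For $y\in Y$ and $L\ge10$, consider the least $t$ for which there are $Q\in O(d)$ and points $y_\lambda\in Y$ with
$$|y_\lambda-y-Q\lambda|\le t\qquad(\lambda\in\Lambda_L).$$
Put $\Delta_L(y)=\min(t,t_0)$ and $\mathcal A=\sum_y\Delta_{10}(y)^2$. A family $(y_\lambda)$ with error less than $t_0$ is a *chart* at $y$. It contains all of $Y\cap B_{L-1}(y)$, because $\Lambda$ has covering radius at most $1/\sqrt2$.

If $QS$ and $Q'S$ are within a small distance $t$, the induced permutation of $S$ preserves scalar products. Hence
$$Q'\in QP+O(t).\tag{2}$$
Since $\Lambda_L$ is connected by nearest-neighbor steps, (2) and separation show that a chart is unique up to relabeling by $P$.

As in [LS], let $R_y$ be the orthogonal polar factor of $\sum_{e\in S}(y_e-y)\otimes e$. It is defined up to right multiplication by $P$, and is smooth in the $y_e$. We have $R_y=Q+O(\Delta_L(y))$, so
$$|y_\lambda-y-R_y\lambda|\le CL\Delta_L(y).\tag{3}$$

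We decompose kernels as $f=\sum_{k\ge0}f^{(k)}$, using a smooth radial dyadic partition of unity with $\operatorname{supp}f^{(k)}\subset B_{2^{k+1}}$. Put $L_k=20\cdot2^k$. For a bond $b=\{\lambda,\lambda'\}$ of $\Lambda$ and $v:\Lambda\to\mathbb R^d$, the linearized strain is $\dot\sigma_b(v)=(v_\lambda-v_{\lambda'})\cdot(\lambda-\lambda')$.

**Lemma 5.** *Let $L\ge20$.*

*(i) $\sum_y\Delta_L(y)^2\le CL^{3d}\mathcal A$.*

*(ii) On $\Lambda_L$, any $v$ is within $CL^d\max_{b\subset\Lambda_{2L}}|\dot\sigma_b(v)|$ of an infinitesimal rigid motion.*

*(iii) If $\Delta_{20}(y)<t_0$, then $\Delta_{10}(y)\le C\max|\sigma|$, the maximum being over the bonds of the chart of radius 20.*

*(iv) $\mathcal R(\delta_Y)\le C\mathcal A+C|\{x\in\mathbb T:\operatorname{dist}(x,Y)>1\}|$.*

*Proof.* (i) Let $t$ be the maximum of $\Delta_{10}$ on $Y\cap B_{2L}(y)$. It suffices to show $\Delta_L(y)\le CL^dt$, and we may assume $CL^dt<t_0$. Join 0 to $\lambda\in\Lambda_L$ by at most $L+1$ lattice steps of length at most 3, staying near the segment. Follow this path in $Y$, using the chart of radius 10 at each point reached. By (2), the frame changes by $O(t)$ at each step, and not at all if $d=1$. So the endpoint is within $CL^2t$ of $y+Q\lambda$, and within $CLt$ if $d=1$.

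(ii) The bonds of $\Lambda$ are the edges of a face-to-face tiling by intervals, by triangles, or by regular tetrahedra and octahedra. Each tile is infinitesimally rigid (for $d=3$, by Dehn's theorem on convex simplicial polyhedra). So on each tile $v$ is within $C\max|\dot\sigma_b|$ of an infinitesimal rigid motion. Such a motion is determined by its values on a facet. Chain through adjacent tiles as in (i).

(iii) The finite framework formed by the tiles meeting $\bar B_{10}$ is infinitesimally rigid for the same reason. So its edge-length map is an immersion modulo rigid motions. This gives (iii) for small $t_0$.

(iv) We have $\psi*\delta_{y+R_y\Lambda}=n$, and $h$ and $\nabla h$ vanish on $R_y\Lambda$. Apply (3) to each dyadic piece. For $|x-y|\le1$ and any $N$,
$$|\psi*\delta_Y(x)-n|\le C_N\sum_kL_k^{-N}\Delta_{L_k}(y),\qquad h*\delta_Y(y)\le C_N\sum_kL_k^{-N}\Delta_{L_k}(y)^2 .$$
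Pieces with $\Delta_{L_k}(y)=t_0$ are bounded using separation alone. For other $x$, $\psi*\delta_Y$ is bounded. Now use (i). ∎

Next attach periodic masses $m_y$ with $|m_y-1|<t_0$. An *observable of range $L\ge20$ and size $M$* is a periodic family $\Phi(y)$, $y\in Y$, with the following properties.

- $|\Phi(y)|\le M$ for all $y$.
- When $\Delta_L(y)<t_0$, the value $\Phi(y)$ is a fixed $C^2$ function $\Phi$ of the chart data $(y_\lambda,m_{y_\lambda})_{\lambda\in\Lambda_L}$. This function is invariant under rigid motions and under relabeling by $P$.
- On the $t_0$-neighborhood of $(\lambda,1)_\lambda$, this function and its first two derivatives are bounded by $M$, with respect to the maximum norm.

Put $\bar\Phi(a,m)=\Phi\big((a\lambda,m)_\lambda\big)$.

**Lemma 6 (cancellation).** *With $\bar\Phi$ and its derivatives evaluated at $(1,1)$,*
$$\Big|\sum_y\Phi(y)-\bar\Phi\sum_y1-\frac{2\,\partial_a\bar\Phi}{|S|}\sum_{\rm bonds}\sigma-\partial_m\bar\Phi\sum_y(m_y-1)\Big|\le CML^{4d}\Big(\mathcal A+\sum_y(m_y-1)^2\Big).$$

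*Proof.* Let $\Phi'$ be the differential of $\Phi$ in the positions at $(\lambda,1)_\lambda$. It vanishes on infinitesimal rigid motions. By Lemma 5(ii) and Hahn–Banach,
$$\Phi'(v)=\sum_{b\subset\Lambda_{2L}}\beta_b\dot\sigma_b(v),\qquad\sum_b|\beta_b|\le CML^d .$$
Averaging over $P$, we may take $\beta$ to be $P$-invariant. The choice $v_\lambda=\lambda$ gives $\sum_b\beta_b=\partial_a\bar\Phi$. Since $P$ is transitive on $S$, the sum of $\beta_b$ over the translates of any one bond is $2\partial_a\bar\Phi/|S|$. The mass derivatives $\alpha_\lambda$ are $P$-invariant, with $\sum|\alpha_\lambda|\le M$ and $\sum\alpha_\lambda=\partial_m\bar\Phi$.

Let
$$Y_1=\{\Delta_{2L}<t_0\}\ \supset\ Y_2=\{\Delta_{5L}<t_0/2\}\ \supset\ Y_3=\{\Delta_{8L}<t_0/4\}.$$
By Lemma 5(i), $Y\setminus Y_3$ has at most $CL^{3d}\mathcal A$ points per period.

For $y\in Y_1$, let $\sigma_b(y)$ be the strain of the bond labeled $b$ in its chart. It differs from the linearized strain by $O(\Delta_{2L}(y)^2)$. Taylor's formula gives
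$$\Phi(y)=\bar\Phi+\sum_b\beta_b\sigma_b(y)+\sum_\lambda\alpha_\lambda(m_{y_\lambda}-1)+O\Big(ML^d\Delta_{2L}(y)^2+M\max_\lambda(m_{y_\lambda}-1)^2\Big).$$
Sum over $y\in Y_1$. By Lemma 5(i), the remainders obey the claimed bound.

If $y\in Y_2$, the charts of radius $2L$ containing $y$ are, up to $P$, exactly the shifts of its own larger chart. So each bond at $y$ receives the total coefficient $2\partial_a\bar\Phi/|S|$, and $m_y-1$ receives $\partial_m\bar\Phi$.

The chart of radius $2L$ at a point of $Y_3$ lies in $Y_2$. So all terms not yet accounted for come from points outside $Y_3$, and each such point contributes at most $CML^d$. ∎

## 4. Proof of Theorem 1(a)

Since $F(u)=F(|u|)+\kappa\int J(u)$, we may assume $u\ge0$. Put $\rho=u^2$.

### 4.1 Clusters and defects

Let $\omega_z(x)=\langle x-z\rangle^{-d-1}$, and define
$$e_\nu(z)=\int_{\mathbb R^d}\omega_z(\psi*\nu-n)^2dx+\int_{\mathbb R^d}\omega_z\,(h*\nu)\,d\nu .$$
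Then $\int_{\mathbb T}e_\nu=C\mathcal R(\nu)$. Moreover, using $\psi>0$ for the second bound,
$$e_\nu(z')\le C\langle z-z'\rangle^{d+1}e_\nu(z),\qquad\nu(B_1(z))^2\le C(1+e_\nu(z)).\tag{4}$$
So if $e_{\nu_j}(0)\to0$, then $\nu_j(B_1(x))\le C\langle x\rangle^{(d+1)/2}$. By Lemma 3, a subsequence converges vaguely to a rigid image of $\delta_\Lambda$. We refer to this as *compactness*.

Let $Z(x)$ be $x$ times a smooth radial cutoff that equals 1 on $B_{1/20}$ and is supported in $B_{1/10}$. Call $y$ a *peak* if
$$\rho(B_{1/50}(y))>\tfrac12\qquad\text{and}\qquad\int Z(x-y)\rho(x)\,dx=0 .$$
If $\rho_j\to\delta_\Lambda$ vaguely, the last integral converges in $C^1$ to $\lambda-y$ on each ball $\bar B_{1/30}(\lambda)$. So in a bounded region there is eventually exactly one peak near each lattice point, and no other.

Fix a small $\eta>0$. A *site* is a peak with $e_\rho(y)\le\eta$, and $Y$ is the set of sites. For a site $y$, let $C_y$ be its Voronoi cell among all peaks. Define $R_y$ as in §3, using the neighboring peaks. Put
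$$m_y=\frac{\rho(B_{1/10}(y))}{\int_{B_{1/10}}u_*^2},\qquad u^y=u_*(R_y^T(\cdot-y)),\qquad V^y=V(R_y^T(\cdot-y)).$$

Write $o_\eta(1)$ for quantities that tend to 0 as $\eta\to0$ and $(w,\kappa)\to(w_0,0)$. By compactness, the peaks within distance 100 of a site $y$ form an $o_\eta(1)$-perturbation of $y+R_y\Lambda$, and
$$|m_y-1|+\int_{B_{0.8}(y)}|x-y|^2\rho+\|w*\rho-1-V^y\|_{C^2(B_1(y))}=o_\eta(1).\tag{5}$$
In particular §3 applies to $Y$, and $B_{0.45}(y)\subset C_y\subset B_{0.75}(y)$.

Let $G=\bigcup_{y\in Y}C_y$ and $\theta=\min\{1,10\operatorname{dist}(\cdot,G^c)\}$. Put $\rho_b=(1-\theta)\rho$.

By compactness and (4), there is $\eta_1>0$, depending on $\eta$, with the following property. If $e_\rho(z)<\eta_1$, then $B_1(z)$ contains a peak and all peaks in $B_{100}(z)$ are sites. Put
$$\Omega=\{z\in\mathbb T:e_\rho(z)\ge\eta_1\},\qquad\mathcal B=\int_\Omega(1+e_\rho),\qquad\mathcal D=\mathcal A+\sum_y(m_y-1)^2+\mathcal B .$$
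The set $\Omega$ contains the 10-neighborhoods of $\{\theta<1\}$ and of every site with $\Delta_{20}=t_0$. With (4), this gives
$$\#\{y:\Delta_{20}(y)=t_0\}+\int_{\{\theta<1\}}(1+\rho)+\int_{\mathbb T}\rho_b(B_1(z))^2dz\le C\mathcal B.\tag{6}$$

### 4.2 The aligned crystal

Let $\zeta\ge0$ be smooth, radial and positive exactly on $B_{0.8}$. Put $\phi=u_*\,\zeta/(\zeta*\delta_\Lambda)$. This function is $P$-invariant, and $\sum_\lambda\phi(\cdot-\lambda)=u_*$. Also $\phi^2\rightharpoonup\delta_0$ and $\kappa\int|\nabla\phi|^2\to0$. Define
$$\phi_y=\sqrt{m_y}\,\phi(R_y^T(\cdot-y)),\qquad U=\sum_{y\in Y}\phi_y,\qquad\xi=u-U,$$
$$\tau=\theta(\rho-U^2),\qquad\tilde\rho=\rho-\tau=\rho_b+\theta U^2,\qquad\nu_Y=\sum_{y\in Y}m_y\delta_y,\qquad\nu=\rho_b+\nu_Y,$$
$$X_y^2=\int_{C_y}\theta\,(\sqrt\kappa+|x-y|^2)\xi^2,\qquad\mathcal X=\sum_yX_y^2 .$$
By (5), $X_y=o_\eta(1)$.

On the *core* $B_{1/10}(y)$ we have $\theta=1$ and $U=\sqrt{m_y}\,u^y$. Off the cores, $U=O(\kappa^\infty)$ in $C^4$. By the definitions of $m_y$ and of a peak, and since $u_*$ is even, $\tau$ satisfies the alignment conditions
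$$\int_{B_{1/10}(y)}\tau=0,\qquad\int Z(x-y)\tau=0 .$$
Subtract $f(y)\mathbf 1_{B_{1/10}(y)}+\nabla f(y)\cdot Z(\cdot-y)$ from a test function $f$, and use $\tau=\theta(2U\xi+\xi^2)$. This yields
$$\Big|\int_{C_y}f\tau\Big|\le C\|f\|_{C^2(B_1(y))}\int_{C_y}|x-y|^2|\tau|\le C\|f\|_{C^2(B_1(y))}\,X_y\big(X_y+o(1)\big).\tag{7}$$

We also write $U^2=\sum_{y\in Y}\varrho_y$ with $\varrho_y=\phi_yU$. Distinct $\phi_y$ overlap only off the cores. So Lemma 4(i) gives
$$\varrho_y(y+R_yx)=m_y\phi(x)^2+O(\kappa^\infty),\tag{8}$$
with remainder supported in $\bar B_{0.8}$. Inside a chart, the remainder depends on boundedly many positions and masses. Its first two derivatives in these variables are also $O(\kappa^\infty)$.

### 4.3 Removing the fluctuation

Let $W=V^y$ on $C_y$, and let $r=-\kappa\Delta U+WU$ on $G$. Expanding $u=U+\xi$ and integrating by parts,
$$\kappa\int\theta|\nabla u|^2=\kappa\int\theta|\nabla U|^2-\int W\tau+\int\theta\big(\kappa|\nabla\xi|^2+W\xi^2\big)+2\int\theta r\xi-2\kappa\int\xi\,\nabla\theta\cdot\nabla U .$$
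By Lemma 4, the third term is at least $c\mathcal X$, with $c$ independent of $\eta$. By (6), the last term is $o(1)\mathcal B$.

On $C_y$ we have $r=(-\kappa\Delta+V^y)(U-\sqrt{m_y}\,u^y)$. This vanishes on the core. Off the core, Lemma 4(i) and (3) give
$$|r|\le o(1)\Big(\Delta_{10}(y)+\max_{|y'-y|\le10}|m_{y'}-1|\Big).$$
If $\Delta_{10}(y)=t_0$, this just says $r=o(1)$. So the fourth term is $o(1)(\mathcal D+\mathcal X)$.

For the interaction,
$$E_w(\rho)-\int W\tau=E_w(\tilde\rho)+\int(w*\tilde\rho-1-W)\tau+\tfrac12I_w(\tau,\tau).\tag{9}$$
Since $w\in X$, (7) gives
$$\|w*\tau\|_{C^2(B_1(y))}\le o_\eta(1)\sum_{y'\in Y}\langle y-y'\rangle^{-s}X_{y'} .$$
Applying (7) again gives $|I_w(\tau,\tau)|\le o_\eta(1)\mathcal X$. With (5), we also get
$$g_y:=\|w*\tilde\rho-1-V^y\|_{C^2(B_1(y))}=o_\eta(1).$$

We claim that $\sum_yg_y^2\le C\mathcal D$. Write
$$w*\tilde\rho-1-V^y=w*\big[(1-\theta)(\rho-U^2)\big]+\sum_kw^{(k)}*\big(U^2-(u^y)^2\big).$$
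The first term contributes at most $C\mathcal B$, by (6) and Young's inequality.

In the $k$-th term, $(u^y)^2$ is what $U^2$ becomes for the perfect data $(y+R_y\lambda,1)$. Since $\|w^{(k)}\|_{C^4}\le CL_k^{-s}$, (3) and (8) bound the $C^2(B_1(y))$ norm of this term by
$$CL_k^{d-s}\Big(L_k\Delta_{L_k}(y)+\max_{|y'-y|\le2L_k}|m_{y'}-1|\Big).$$
When $L_k\Delta_{L_k}(y)$ is not small, this bound is trivial. By Lemma 5(i), its $\ell^2$ norm in $y$ is at most $CL_k^{1+5d/2-s}\mathcal D^{1/2}$. This is summable in $k$, which proves the claim.

By (7), the middle term of (9) is at most $C\sum_yg_yX_y(X_y+o(1))\le o_\eta(1)\mathcal X+o(1)\mathcal D$ in absolute value. We now fix $\eta$ small enough to absorb the terms $o_\eta(1)\mathcal X$. Constants may depend on $\eta$ from here on. We have shown
$$F(u)\ge\kappa\int\theta|\nabla U|^2+E_w(\tilde\rho)+c\mathcal X-o(1)\mathcal D.\tag{10}$$

### 4.4 Comparison with the classical energy

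By (6), both $I_{w-w_0}(\rho_b,\rho_b)$ and $\int(1-\theta)(U^2+|\nabla U|^2)$ are $o(1)\mathcal B$, and $\rho_b(\mathbb T)\le C\mathcal B$. By (8), $\|w*(\theta U^2)-w_0*\nu_Y\|_\infty=o(1)$. Expanding the quadratic forms gives
$$\kappa\int\theta|\nabla U|^2+E_w(\tilde\rho)+p|\mathbb T|-\mathcal H_{w_0}(\nu)=F(U)-E_{w_0}(\nu_Y)+(p-p_0)|\mathbb T|+o(1)\mathcal B.\tag{11}$$

Let $v_y=\int_{B_{0.8}(y)}\zeta(x-y)/(\zeta*\delta_Y)(x)\,dx$. Then $\sum_yv_y=|\mathbb T|+O(\mathcal B)$. So, up to $o(1)\mathcal B$, the right side of (11) is $\sum_{k\ge-1}\sum_y\Phi_k(y)$, where
$$\Phi_{-1}(y)=\kappa\int_{\mathbb R^d}\nabla\phi_y\cdot\nabla U-\int_{\mathbb R^d}\varrho_y+m_y+(p-p_0)v_y,$$
and, for $k\ge0$,
$$\Phi_k(y)=\frac12\sum_{y'\in Y}\Big[\iint w^{(k)}(x-x')\varrho_y(x)\varrho_{y'}(x')-m_ym_{y'}w_0^{(k)}(y-y')\Big].$$

These are observables. The first has range 20 and size $o(1)$. Indeed, its diagonal part is $m_y(\kappa\int|\nabla\phi|^2-\int\phi^2+1)$, the overlap terms are $O(\kappa^\infty)$ with two derivatives, and $v_y$ is smooth in a chart.

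For $k\ge0$, the range is $L_k$. By (8), each of the $O(L_k^d)$ nonzero brackets equals
$$m_ym_{y'}\Big[\iint w^{(k)}(y-y'+R_yx-R_{y'}x')\phi(x)^2\phi(x')^2-w_0^{(k)}(y-y')\Big]+O(\kappa^\infty)L_k^{-s}.$$
Since $\phi^2\rightharpoonup\delta_0$ and $w\to w_0$ in $X$, this is $o(1)L_k^{-s}$ together with two derivatives, uniformly in $k$. So $\Phi_k$ has size $o(1)L_k^{d-s}$.

Now evaluate the same formulas on $Y=a\Lambda$ with constant masses $m$, so that $U$ becomes $U_{a,m}=\sqrt m\sum_\lambda\phi(\cdot-a\lambda)$. On a fixed neighborhood of $(1,1)$, the $k$-th term is $O(L_k^{d+1-s})$ in $C^1$. So the series converges in $C^1$, and on the torus $\mathbb R^d/a\Lambda$,
$$\sum_k\bar\Phi_k(a,m)=\big[F(U_{a,m})+pa^d/n\big]-\mathcal H_{w_0}(m\delta_{a\Lambda}).$$
Both terms on the right are $C^1$ and nonnegative, by (1) and coercivity. Both vanish at $(1,1)$. Hence their gradients vanish there too.

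So when Lemma 6 is summed over $k$, the three main terms cancel exactly. What remains is at most $o(1)\sum_kL_k^{5d-s}\mathcal D=o(1)\mathcal D$, because $s>5d$. With (10), (11) and coercivity,
$$F(u)+p|\mathbb T|\ge c\big(\mathcal R(\nu)+\mathcal X\big)-o(1)\mathcal D.\tag{12}$$

### 4.5 Closing the estimate

We show that
$$\mathcal D\le C\big(\mathcal R(\nu)+\mathcal X\big).\tag{13}$$

*Defects.* We have $e_\rho(z)-e_\nu(z)=\int_{\mathbb R^d}f_z\,d(\rho-\nu)$, where
$$f_z=\psi*\big[\omega_z(\psi*(\rho+\nu)-2n)\big]+\omega_z\,(h*\rho)+h*(\omega_z\nu).$$
For a site $y$, (4) gives $(\rho+\nu)(B_1(x))\le C\langle x-y\rangle^{(d+1)/2}$. Since $\psi$ and $h$ are Schwartz functions, $\|f_z\|_{C^2(B_1(y))}\le C\omega_z(y)$. Now $\rho-\nu=\tau+(\theta U^2-\nu_Y)$, so (7) and (8) give
$$e_\rho(z)\le e_\nu(z)+C\sum_{y\in Y}\omega_z(y)X_y^2+o(1).$$
On $\Omega$, the last term is eventually at most $\eta_1/2\le e_\rho/2$. Integrating over $\Omega$ bounds $\mathcal B$ as in (13).

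*Positions.* Since $h\ge c\sigma^2$ on bonds, $\sum\sigma^2\le C\mathcal R(\nu)$. Lemma 5(iii) and (6) give $\mathcal A\le C(\mathcal R(\nu)+\mathcal B)$.

*Masses.* Let $\alpha=\sum_{y\in Y}(m_y-1)\delta_y=\nu-\delta_Y-\rho_b$. By Lemma 5(iv) and (6),
$$\|\psi*\alpha\|_{L^2(\mathbb T)}^2\le C(\mathcal R(\nu)+\mathcal A+\mathcal B).$$
We conclude by Ingham's method (see [KL]). Let $k_1=0.99k_0$. The first Dirichlet eigenvalue of $B_{0.45}$ is $(j/0.45)^2$, with $j=\pi/2,\ 2.404\ldots,\ \pi$ for $d=1,2,3$. In each case it is less than $k_1^2$. Choose a real radial $f\in C_c^\infty(B_{0.45})$ with $\|\nabla f\|_2<k_1\|f\|_2$, and put $K=(\Delta+k_1^2)(f*f)$.

Then $K$ is supported in $B_{0.9}$, $K(0)>0$, and $\hat K=(k_1^2-|k|^2)\hat f^2\le C\hat\psi^2$. Hence
$$K(0)\sum_y(m_y-1)^2=I_K(\alpha,\alpha)\le C\|\psi*\alpha\|_{L^2(\mathbb T)}^2 .$$
This proves (13).

By (12) and (13), eventually
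$$F(u)+p|\mathbb T|\ge c(\mathcal D+\mathcal X)$$
for all tori and all $u$.

Finally, fix such a pair $(w,\kappa)$ and a radius $R$, and let $L=2R+20$. The points within distance $L$ of $\{\theta<1\}$ have measure at most $C_R\mathcal B$, by a covering argument. Any other point $z$ lies in some $C_y$, and
$$D_R(u,z)\le\|\xi\|_{L^2(B_R(z))}+\|U-u^y\|_{L^2(B_R(z))}\le C_{\kappa,R}\Big(\Delta_L(y)+\sum_{|y'-y|\le2L}\big(X_{y'}+|m_{y'}-1|\big)\Big).$$
By Lemma 5(i), $\int_{\mathbb T}D_R^2\le C_{\kappa,R}(\mathcal D+\mathcal X)$. This proves (a). ∎

## 5. Proof of Theorem 1(b)–(d)

Here $w$ and $\kappa$ are fixed. Let $F_Q$ denote the energy with all integrals restricted to $Q$.

**(c).** An infinite ground state solves $-\kappa\Delta u+(w*|u|^2-1)u=0$. The potential is bounded in $C^1$, so $u$ is bounded in $C^2$. Since $s>d+1$, bounded densities in a cube $Q$ of side $L$ and in its complement have interaction $O(L^{d-1})$.

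Replace $u$ by $u_*$ inside $Q$, interpolating in a boundary layer of unit width. Minimality gives $F_Q(u)\le-pL^d+CL^{d-1}$. Now cut $u$ off in the same layer, extend it periodically, and apply (a). This gives (c).

**(b).** Let $v=u_*$ outside a bounded set. Repeat this perturbation $N\Lambda$-periodically, apply (a), and let $N\to\infty$. The interaction between different copies tends to zero, so the perturbation does not lower the energy. Thus $u_*$ is an infinite ground state.

If $u$ is a periodic infinite ground state, (c) forces $J(u)=0$ and $D_R(u,\cdot)=0$ for all $R$. Since $\mathcal M$ is compact in $L^2_{\rm loc}$, we get $|u|\in\mathcal M$. Then $|u|>0$, and $J(u)=0$ makes the phase constant.

**(d).** By (c), $J(u)$ and each $D_R(u,\cdot)^2$ are integrable on $\mathbb R$. Choose $x_j^\pm\to\pm\infty$ with $D_j(u,x_j^\pm)\le1/j$. After shifting these points by at most one period and passing to a subsequence,
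$$u(x_j^\pm+\cdot)\to e^{i\varphi_\pm}u_*\quad\text{in }C^1_{\rm loc}.$$
The phases $\varphi_\pm$ are constant because $J(u)$ is integrable.

Let $Q_j=[x_j^-,x_j^+]$, of length $\ell_j$. Choose $a_j=1+O(1/\ell_j)$ with $\ell_j/a_j\in\mathbb N$, and put $v_j=u_*((\cdot-x_j^-)/a_j)$. The energy per unit length of $u_*(\cdot/a)$ is differentiable in $a$, and by (1) it is minimal at $a=1$. So on the torus of length $\ell_j$,
$$F(v_j)+p\ell_j=\ell_j\,o(|a_j-1|)\to0 .$$

Multiply $v_j$ by an affine phase running from $\varphi_-$ to $\varphi_+$, which costs $O(1/\ell_j)$. A correction near the endpoints, tending to 0 in $H^1$, makes it match $u$ there. Its interaction with the exterior of $Q_j$ differs from that of $u$ by $o(1)$, by dominated convergence and $\int|x||w|<\infty$. Minimality therefore gives $F_{Q_j}(u)\le F_{Q_j}(v_j)+o(1)$.

Let $u_j$ be the periodic extension of $|u|$ from $Q_j$, after a similar correction. Both $u_j$ and $v_j$ converge to $u_*$ around the endpoints. So their interactions across the endpoints also differ by $o(1)$. Hence, on the torus,
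$$F(u_j)+p\ell_j+\kappa\int_{Q_j}J(u)\le F(v_j)+p\ell_j+o(1)\to0 .$$
On any fixed interval, $u_j=|u|$ for large $j$. So (a) gives $J(u)=0$ and $D_R(u,\cdot)=0$ for all $R$. Conclude as in (b). ∎

## 6. Proof of Theorem 2

Parts (i) and (iii) use a linear programming bound of the type in [CK, S1].

**Criterion.** *Let $w=g+f$, where $g$ is continuous and $O(\langle x\rangle^{-d-1})$. Suppose that $\hat g$ is positive on $B_{k_\Lambda}$ and zero elsewhere, that $f=0$ on $\Lambda$, and that $f\ge ch$. Then $\mathcal H_w\ge c'\mathcal R$.*

Indeed, Poisson summation gives $\gamma_w=n\hat g(0)$. So
$$\mathcal H_w(\nu)=\tfrac12I_g(\nu-n,\nu-n)+\tfrac12I_f(\nu,\nu),$$
and $\hat g\ge c\hat\psi^2$ because $k_0<k_\Lambda$.

### 6.1 The van der Waals potential

For $b\in[7\pi/(6\sqrt3),\sqrt5]$, let $t=\sqrt3b-\pi\in[\pi/6,\pi/4)$. Then $2\sin^2(be^{i\pi/6})=A-iB$, where
$$A=1+\cos t\cosh b\ >\ B=\sin t\sinh b\ >\ 0 .$$
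The positive numbers
$$\alpha=\frac{2(A-B/\sqrt3)}{A^2+B^2},\qquad\beta=\frac{4B}{\sqrt3(A^2+B^2)}$$
satisfy $(\alpha+\beta e^{i\pi/3})\sin^2(be^{i\pi/6})=1$. Their difference is $\beta-\alpha=2(\sqrt3B-A)/(A^2+B^2)$.

At the left endpoint, $t=\pi/6$ and $\beta-\alpha<0$. At $b=\sqrt5$ we have $A=4.521\ldots$, $B=3.088\ldots$ and $\sinh^2b=21.38\ldots$, so $\beta-\alpha>0.05>1/\sinh^2b$. Fix $b$ in between with $\beta-\alpha=1/\sinh^2b$.

The even real function $1-(\alpha+\beta x^2)\sin^2bx$ now vanishes at $i$ and at $e^{i\pi/6}$, hence at all six roots of $1+x^6$. So
$$g(x)=\frac{1-(\alpha+\beta x^2)\sin^2bx}{1+x^6}$$
is entire of exponential type $2b$, and is $O(x^{-4})$ on $\mathbb R$. By Paley–Wiener, $\hat g$ is continuous and supported in $[-2b,2b]$.

Taking the Fourier transform of $(1+x^6)g$ gives, on $k>0$,
$$(\partial_k^6-1)\hat g=\tfrac\pi2(\beta\partial_k^2-\alpha)\delta_{2b}.$$
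The unique solution vanishing for $k>2b$ is
$$\hat g(2b-r)=\frac\pi2\sum_{j\ge0}\frac{r^{6j+3}}{(6j+3)!}\Big(\beta-\frac{\alpha r^2}{(6j+4)(6j+5)}\Big),\qquad0<r\le2b .$$
Every term is positive, since $r^2\le20$ and $\beta>\alpha$.

Dilate so that $\pi/b$ becomes the unit length. Then $f=w-g$ vanishes on $\mathbb Z$, and $f\ge c\langle x\rangle^{-4}\sin^2\pi x$. Since $|\sin\pi x^2|\le C\langle x\rangle|\sin\pi x|$, we get $f\ge ch$. The criterion applies. ∎

### 6.2 Smoothed steps

Fix a small $\eta>0$, and then take $\varepsilon\ll\eta$. The constants $C$ do not depend on either.

**Choice of scale.** Take $t_1\le1/2$ with $\Theta'''\le0$ on $[-2t_1,0]$. Consider $w(r)=\Theta\big(((1-\varepsilon t)r-1)/\varepsilon\big)$ for $t\in[0,t_1]$. It equals 1 for $r\le1-\varepsilon$ and 0 for $r\ge1+\varepsilon$, so $\gamma:=\gamma_w=1+|S|w(1)$. By the intermediate value theorem, we can choose $t$ with
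$$w'(1)=-\gamma/(d+1).$$

On $[1-\varepsilon t_1,\infty)$, $w$ is convex and $w'$ is concave. Convexity gives $w(1)=O(\varepsilon)$. We claim
$$w(1+\sigma)\ge w(1)+w'(1)\sigma+\frac{\sigma^2}{6\eta}\qquad(-\varepsilon\le\sigma\le\eta).\tag{14}$$
For $\sigma\ge-\varepsilon t_1$, this follows from the concavity of $w'$ and from $w'(1+\eta)-w'(1)\ge1/3$. For the remaining $\sigma$, the left side is at least $\Theta(-t_1)$ and the right side is $O(\varepsilon)$.

**Reduction to separated atoms.** We use the merging argument of Motzkin and Straus [MoS]. For small $c_1>0$, the function $w_2=2(\psi*\psi+c_1h)$ satisfies $w_2(x)\le w_2(0)-c|x|^2$ on $B_1$. Also $c_1\mathcal R\le\mathcal H_{w_2}\le\mathcal R$. So it suffices to show $\mathcal H_{w-c_2w_2}\ge0$ for some $c_2>0$.

By weak continuity we may take $\nu$ with finitely many atoms per period. We may also replace $\Gamma$ by $N\Gamma$ with $N$ large. The periodization of $w-c_2w_2$ is then minimized over $B_{1-\varepsilon}$ at 0, since the added tail is even and small in $C^2$. So the energy is concave under transfer of mass between two atoms at distance less than $1-\varepsilon$. One of the two can be removed without raising the energy.

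It therefore remains to prove $\mathcal H_w(\nu)\ge c\mathcal R(\nu)$ for $\nu=\sum_{y\in Y}m_y\delta_y$, where $Y$ is $(1-\varepsilon)$-separated.

**Cell estimates.** Put $b_y=m_y-1$. Let $T_y$ be the Voronoi cell of $y$ intersected with $B_1(y)$, and let $O=\{x\in\mathbb T:\operatorname{dist}(x,Y)>1\}$. Then $\mathcal H_w(\nu)=\sum_yH_y+\frac12\gamma n|O|$, where
$$H_y=\tfrac12m_y^2-\gamma m_y+\tfrac12\sum_{y'\ne y}w(y-y')m_ym_{y'}+\tfrac12\gamma n|T_y| .$$
A point has at most $|S|$ neighbors within distance $1+\eta$. Call it *regular* if it has exactly $|S|$.

In a 1-separated planar set, each Voronoi cell has area at least $\sqrt3/2$, with equality only for the regular hexagon of inradius $1/2$ [FT]. A cell not contained in $B_1(y)$ has $|T_y|>0.95$, by convexity. By compactness, irregular points therefore satisfy $n|T_y|\ge1+c_\eta$ for small $\varepsilon$. For $d=1$ this is obvious. Since $w\ge0$ and $\gamma=1+O(\varepsilon)$, we get
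$$H_y\ge\tfrac14b_y^2+\tfrac14c_\eta\qquad\text{for irregular }y .$$

For a regular point, let $\sigma=|y-y'|-1$ for each neighbor $y'$. Then
$$n|T_y|\ge1+\frac1{d+1}\sum\sigma-C\sum\sigma^2 .$$
For $d=1$ this is immediate. For $d=2$, the area is a smooth function of the six strains and the six angular gaps $\vartheta_i=\pi/3+O(\eta)$. At $\sigma=0$ it equals $\frac14\sum\tan(\vartheta_i/2)\ge\frac{\sqrt3}2+c\sum(\vartheta_i-\frac\pi3)^2$. Its $\sigma$-derivatives there are $\frac1{2\sqrt3}+O(\max|\vartheta_i-\frac\pi3|)$. Taylor's formula and Young's inequality give the claim.

With (14), a regular point thus satisfies $H_y\ge\frac12b_y^2+\frac12\sum_{y'}\Pi_{yy'}$, where
$$\begin{aligned}\Pi_{yy'}&=w(1)(b_{y'}-b_y+b_yb_{y'})+w'(1)\sigma(m_ym_{y'}-1)+\sigma^2\Big(\frac{m_ym_{y'}}{6\eta}-C\Big)\\&\ge w(1)(b_{y'}-b_y)+\sigma^2-C\eta(b_y^2+b_{y'}^2).\end{aligned}$$
If $|b_y|,|b_{y'}|\le\frac12$, the last step is Young's inequality. Otherwise it follows from $|\sigma|\le\eta$ and $b_y^2+b_{y'}^2\ge\frac14$.

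The terms $w(1)(b_{y'}-b_y)$ cancel between regular neighbors. If $y'$ is irregular, they are $O(\varepsilon)(1+b_y^2+b_{y'}^2)$. Summing,
$$\mathcal H_w(\nu)\ge c\Big(\sum_yb_y^2+\sum_{y\text{ regular}}\ \sum_{y'}\sigma^2+\#\{\text{irregular points}\}+|O|\Big).\tag{15}$$

**Conclusion.** The neighbors of a regular point form a rotated copy of $S$, up to $O(\eta)$. So if all points in $B_{50}(y)$ are regular, chaining gives $\Delta_{20}(y)=O(\eta)<t_0$. By Lemma 5(iii), the right side of (15) controls $\mathcal A$. By Lemma 5(iv), it controls $\mathcal R(\delta_Y)$. Finally, $m_ym_{y'}\le2+b_y^2+b_{y'}^2$ and Young's convolution inequality give $\mathcal R(\nu)\le C\mathcal R(\delta_Y)+C\sum_yb_y^2$. ∎

### 6.3 Repulsive potentials in three dimensions

On $\mathbb R^5$, take a radial $f$ whose Fourier transform is smooth, positive on $B_{k_\Lambda/2}$ and zero elsewhere. Let $q=f^2*e^{-|\cdot|^2/2}$. Then $q\ge ce^{-|x|^2}$, and $\hat q$ is positive on $B_{k_\Lambda}$ and zero elsewhere. For $x\in\mathbb R^3$, put
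$$g(x)=\int_{\mathbb R^2}q(x,x')\,dx'=2\pi\int_{|x|}^\infty t\,q(t)\,dt .$$
Since $\hat g(k)=\hat q(k,0)$, the criterion shows that the positive Schwartz function $w=g+\varepsilon h$ is coercive for every $\varepsilon>0$. Moreover $g'(r)\le-cre^{-r^2}$ and $|h'(r)|\le Cre^{-r^2}$. So $w$ is strictly decreasing for small $\varepsilon$. ∎
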